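\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bO}{\partial\Omega}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Pointwise Convergence Rates\\ for Elliptic Homogenization in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For symmetric elliptic systems with rapidly oscillating periodic coefficients in a bounded Lipschitz domain, we prove that $|u_\e-u_0|\le \e H$, with one function $H$ for all $\e$. The function $H$ is as integrable as $\nabla u_0$, and the method gives the exact order of the error in $L^q$ for a range of $q$ that contains all large $q$ when the equation is scalar or $d\le3$. Under the Dirichlet condition, the radial maximal function of $H$ lies in $L^2(\bO)$. Under the Neumann condition this fails, even if the domain, the coefficients and the data are smooth. In that case the sharp almost everywhere rate on the boundary along $\e=2^{-k}$ is $\e\ln|\ln\e|$.
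\end{abstract}

\section{Introduction}

Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, $d\ge2$. Let $\cL_\e=-\dv(A(x/\e)\nabla)$, where $A$ is elliptic and periodic, and let $\cL_0=-\dv(\hat A\nabla)$ be the homogenized operator. For $\e\ge0$ let $u_\e\in H^1(\Omega;\R^m)$ solve $\cL_\e u_\e=F$ in $\Omega$ with one of the conditions
$$
\text{(D)}\quad u_\e=f\ \text{ on }\bO,\qquad\qquad
\text{(N)}\quad \frac{\partial u_\e}{\partial\nu_\e}=g\ \text{ on }\bO,\quad \int_\Omega u_\e=0 ,
$$
where $\int_\Omega F+\int_{\bO}g=0$ in case (N). For $2\le s\le\infty$ we measure the data by
$$
N_s=\|F\|_{L^s(\Omega)}+\|f\|_{W^{1,s}(\bO)}\quad\text{or}\quad
N_s=\|F\|_{L^s(\Omega)}+\|g\|_{L^s(\bO)} ,
$$
respectively. For symmetric H\"older continuous $A$, Kenig, Lin and Shen \cite{KLS} proved that in both cases, for every $\sigma>0$,
\begin{equation}\label{kls}
\|u_\e-u_0\|_{L^2(\Omega)}\le C\e|\ln\e|^{\frac12+\sigma}N_2,\qquad
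\|\cM(u_\e-u_0)\|_{L^2(\bO)}\le C\e|\ln\e|^{\frac32+\sigma}N_2 ,
\end{equation}
where $\cM$ is the radial maximal operator recalled in Section 2. Estimates of this kind concern one value of $\e$ and one norm at a time. Our aim is to bound the error at each point and for all $\e$ simultaneously.

We assume throughout that $A(y)$ is a real symmetric linear map of $\R^{m\times d}$ such that
\begin{equation}\label{ell}
\mu|\xi|^2\le A(y)\xi\cdot\xi\le\mu^{-1}|\xi|^2,\qquad A(y+z)=A(y)\quad\text{for }z\in\mathbb Z^d .
\end{equation}
If $m\ge2$ we assume, as in \cite{KLS}, that $A$ is H\"older continuous. If $m=1$, it need only be measurable. We call $s\in[2,\infty]$ \emph{admissible} if
$$
m=1,\qquad\text{or}\qquad d\le3,\qquad\text{or}\qquad s\le\frac{2(d-1)}{d-3},
$$
and we always put $q=sd/(d-1)$. The exponent $s=2$ is admissible for all $m$ and $d$.

Our main results are as follows.

\begin{thm}[Dirichlet condition]\label{thmD}
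Let $s$ be admissible and $N_s<\infty$. In case (D) there is a Borel function $H:\Omega\to[0,\infty]$ such that
\begin{equation}\label{point}
|u_\e(x)-u_0(x)|\le \e H(x)\qquad\text{for all }x\in\Omega\text{ and all }0<\e<1/2,
\end{equation}
and
\begin{align}
\|H\|_{L^q(\Omega)}&\le C\big\{\|\nabla u_0\|_{L^q(\Omega)}+N_s\big\},\label{Hq}\\
\|\cM(H)\|_{L^s(\bO)}&\le C\big\{\|\cM(\nabla u_0)\|_{L^s(\bO)}+N_s\big\}.\label{Hs}
\end{align}
If $s=2$, both right-hand sides may be replaced by $CN_2$.
\end{thm}

\begin{thm}[Neumann condition]\label{thmN}
Let $s<\infty$ be admissible and $N_s<\infty$. In case (N) there is a function $H$ satisfying \eqref{point} and \eqref{Hq}. Moreover, for every sequence $(\e_k)_{k\ge1}$ in $(0,1/2)$, the functions
\begin{equation}\label{Nmax}
\sup_{k\ge1}\frac{\cM(u_{\e_k}-u_0)}{\e_k\ln(k+2)}\qquad\text{and}\qquad
\sup_{0<\e<1/2}\frac{\cM(u_\e-u_0)}{\e|\ln\e|}
\end{equation}
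have majorants whose norm in $L^s(\bO)$ is at most $C\{\|\cM(\nabla u_0)\|_{L^s(\bO)}+N_s\}$, and at most $CN_2$ if $s=2$. The constant does not depend on the sequence.
\end{thm}

Every point where $H<\infty$ is a Lebesgue point of all the functions $u_\e-u_0$, and this is how their values are understood. For $s=2$, Theorem \ref{thmD} says that under the hypotheses of \eqref{kls} the logarithms can be deleted and the supremum over $\e$ can then be taken \emph{inside} the norms:
$$
\Big\|\sup_\e\frac{|u_\e-u_0|}{\e}\Big\|_{L^{2d/(d-1)}(\Omega)}+
\Big\|\sup_\e\frac{\cM(u_\e-u_0)}{\e}\Big\|_{L^2(\bO)}\le CN_2 .
$$
Theorem \ref{thmN} also contains \eqref{kls} without logarithms, since any given $\e$ may be taken as $\e_1$. Its boundary estimates are nevertheless weaker than \eqref{Hs}, and this cannot be avoided.

\begin{thm}\label{thmC}
For $d=2$ and $m=1$ there are a $C^\infty$ matrix $A$ and a bounded $C^\infty$ domain $\Omega$ with the following property. Consider case (N) with $F=0$ and with $g$ the first component of the unit normal. Then each of the inequalities
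$$
\limsup_{\e=2^{-k}\to0}\frac{|u_\e(Q)-u_0(Q)|}{\e\ln|\ln\e|}>0,\qquad\qquad
\limsup_{\e\to0}\frac{|u_\e(Q)-u_0(Q)|}{\e|\ln\e|^{1/2}}>0
$$
holds for all $Q$ in a subset of $\bO$ of positive measure.
\end{thm}

Thus the factor $\ln(k+2)$ in \eqref{Nmax} is optimal. It is asked in \cite{KLS} whether the logarithm in the $L^2(\Omega)$ estimate is needed, even for smooth domains. For the norm it is not. For almost everywhere convergence on the boundary it is needed in case (N), and it is not needed in case (D).

The last theorem shows that the terms containing $u_0$ in \eqref{Hq}--\eqref{Hs} are necessary, and it gives the size of the error when they are infinite. Put
$$
\av{v}_{x,r}=\Big(r^{-d}\int_{B(x,r)\cap\Omega}|v|^2\Big)^{1/2},\qquad U_r(x)=\av{\nabla u_0}_{x,r}.
$$
We call $A$ \emph{nondegenerate} if no nonconstant linear function solves $\cL_1u=0$ in $\R^d$.

\begin{thm}\label{thmQ}
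Let $s$ be admissible, with $s<\infty$ in case (N). Let $N_s<\infty$ and $0<\e<1/2$. Then
\begin{equation}\label{upper}
\|u_\e-u_0\|_{L^q(\Omega)}\le C\e\big\{\|U_\e\|_{L^q(\Omega)}+N_s\big\}.
\end{equation}
If $A$ is nondegenerate, then conversely
\begin{equation}\label{lower}
\e\|U_\e\|_{L^q(\Omega)}\le C\big\{\|u_\e-u_0\|_{L^q(\Omega)}+\e N_s\big\},
\end{equation}
and every $H\in L^2(\Omega)$ satisfying \eqref{point} obeys $H\ge c|\nabla u_0|$ a.e. If moreover $u_0$ is not constant, the ratio of $\|u_\e-u_0\|_{L^q(\Omega)}$ to $\e\|U_\e\|_{L^q(\Omega)}$ stays between two positive constants as $\e\to0$.
\end{thm}

In particular, for nondegenerate $A$ the error is $O(\e)$ in $L^q(\Omega)$ if and only if $\nabla u_0\in L^q(\Omega)$. We mention three consequences, all for case (D).
\begin{itemize}
\item If $m=1$ or $d\le3$, and $F=0$, then $\|u_\e-u_0\|_{L^\infty(\Omega)}\le C\e\|\nabla u_0\|_{L^\infty(\Omega)}$.
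\item Let $m=1$, $d\ge3$ and $N_\infty<\infty$. Jerison and Kenig \cite{JK} proved that $\nabla u_0\in L^3(\Omega)$, and that the exponent $3$ is optimal among Lipschitz domains. Hence the error is $O(\e)$ in $L^3(\Omega)$ in every dimension, and $3$ is optimal for each nondegenerate $A$.
\item Let $d=2$ and $N_\infty<\infty$, and let $A$ be nondegenerate. Suppose that $|\nabla u_0|\approx|x|^{\gamma-1}$ near a corner at the origin, with $\gamma<1$, and that $\nabla u_0$ is bounded elsewhere. For $4\le q\le\infty$ the error in $L^q$ has the exact order $\e$, $\e|\ln\e|^{1/q}$ or $\e^{\gamma+2/q}$, according as $\gamma+2/q$ is greater than, equal to, or less than $1$.
\end{itemize}

Two questions are left open. When $\e$ tends to zero through all values, the best power of $|\ln\e|$ in \eqref{Nmax} lies between $1/2$ and $1$, and we have not determined it. For systems with $d\ge4$ we do not treat $s>2(d-1)/(d-3)$. This threshold also appears in Shen's theorem on the $L^s$ Dirichlet problem for constant coefficients \cite{Sh06}.

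Let us review earlier work and outline the proofs. The rate $O(\e)$ in $L^2$ was proved in \cite{KLS} under the extra assumption $u_0\in H^2(\Omega)$. In $C^{1,1}$ domains it holds for measurable coefficients, by the duality arguments of Griso \cite{Gr} and Suslina \cite{Su1,Su2}. Shen \cite{Sh17} obtained it in $L^{2d/(d-1)}$ for Lipschitz domains, again assuming $u_0\in H^2(\Omega)$. Xu \cite{Xu} proved the rate $\e|\ln\e|$ in $L^2$ for Lipschitz domains and measurable coefficients. In smooth domains, pointwise estimates and rates in $L^q$ follow from the asymptotics of Green and Neumann functions in \cite{KLS2}. Maximal function estimates for $u_\e$ itself are due to Kenig and Shen \cite{KS} and, at large scales for measurable coefficients, to Shen and Zhuge \cite{SZ}. In those estimates the supremum over $\e$ stands outside the norm.

We begin in Section 3 with an $O(\e)$ estimate for a single $\e$. We need it with the boundary data measured in $L^p$ for some $p<2$, because a maximal function of the data will be taken later. The smoothing and the duality argument follow \cite{Su1,Sh17}. The term that produces a logarithm is handled with layer potentials, through a cancellation of the kind found in Dahlberg's bilinear estimate \cite{Da}.

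In Section 4 this estimate is localized. As in the proofs of potential estimates \cite{KM}, the result is a recursion from one scale to the next. For $m=1$ or $d\le3$ the recursion is a contraction. For systems in higher dimensions no boundary H\"older estimate is available. There we use a Hilbert--Schmidt argument to find weights that serve all solutions and all $\e$ at once. These weights contract on average, and they contract individually outside a Carleson family of cubes.

Theorems \ref{thmD} and \ref{thmN} are proved in Sections 5 and 6. In case (N) the recursion controls only oscillations, and mean values can add up over many scales. Section 7 shows that they do. There the error is a Hilbert transform with a modulation depending on $\e$, and each boundary point selects its own $\e$. Theorem \ref{thmQ} is proved in Section 8. Section 9 contains the maximal function estimates used in the earlier sections.

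Repeated coordinate indices are summed. We write $b^\e(x)=b(x/\e)$, $\delta(x)=\operatorname{dist}(x,\bO)$ and $O_r=\{x\in\Omega:\delta(x)<r\}$, and from now on $\sigma$ denotes surface measure. Constants may depend on $d$, $m$, $s$, $A$ and $\Omega$. In Theorem \ref{known}, in \eqref{split}--\eqref{layer} and in Section 3 they depend only on $d$, $m$, $\mu$ and the Lipschitz character and size of $\Omega$.

\section{Regularity estimates}

This section collects known estimates and fixes the notation. Let $\cV=H^1_0(\Omega)$ in case (D), and $\cV=\{v\in H^1(\Omega):\int_{\bO}v=0\}$ in case (N). For $G\in L^2(\Omega;\R^{m\times d})$ define $T_\e G\in\cV$ by
$$
\int_\Omega A^\e\nabla T_\e G\cdot\nabla\psi=\int_\Omega G\cdot\nabla\psi\qquad\text{for all }\psi\in\cV ,
$$
and put $\cE_\e u=T_\e((\hat A-A^\e)\nabla u)$. The error $z_\e=u_\e-u_0$ equals $\cE_\e u_0$ in case (D), and $\cE_\e u_0$ minus its mean over $\Omega$ in case (N).

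For $\xi\in\R^{m\times d}$, the corrector $\chi\xi$ is the periodic solution with mean zero of $\dv A(\xi+\nabla\chi\xi)=0$, and $\hat A\xi$ is the mean of $A(\xi+\nabla\chi\xi)$. The matrix $\hat A$ is symmetric and satisfies \eqref{ell}.

Let $(v)^*$ denote the nontangential maximal function, with a large aperture. For $1\le a<\infty$,
\begin{equation}\label{nt}
\|v\|_{L^{ad/(d-1)}(\Omega)}+r^{-1/a}\|v\|_{L^a(O_r)}\le C\|(v)^*\|_{L^a(\bO)} .
\end{equation}

\begin{thm}\label{known}
There is $p$ with $2(d-1)/d<p<2$, depending on $d$, $m$, $\mu$ and the Lipschitz character of $\Omega$, for which the following statements hold. Here $p'=p/(p-1)$.

\textup{(i)} Let $A'$ be constant and symmetric and satisfy \eqref{ell}, and let $p\le a\le p'$. Let $u\in H^1(\Omega)$ solve $\dv A'\nabla u=0$, with Dirichlet data in $H^1\cap W^{1,a}(\bO)$ or Neumann data in $L^2\cap L^a(\bO)$. Then $\nabla u$ has nontangential limits a.e., and $\|(\nabla u)^*\|_{L^a(\bO)}$ is bounded by $C$ times the $W^{1,a}$ norm, respectively the $L^a$ norm, of the data.

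\textup{(ii)} $\|\nabla T_\e G\|_{L^{p'}(\Omega)}\le C\|G\|_{L^{p'}(\Omega)}$, and $\chi\in W^{1,p'}(\mathbb T^d)$.
\end{thm}

Part (i) is the solvability of the regularity and Neumann problems for exponents near $2$; see \cite{DKV,Gao,Sh07}. Part (ii) is the Meyers estimate; see \cite{Book}.

Let $[u]_a$ be the sum of $\|\cL_0u\|_{L^2(\Omega)}$ and of $\|u\|_{W^{1,a}(\bO)}$ or $\|\partial u/\partial\nu_0\|_{L^a(\bO)}$, according to the case. We use this notation only when $[u]_2<\infty$. Let $u'$ be the Newtonian potential of $1_\Omega\cL_0u$, cut off far from $\Omega$, and let $u''=u-u'$. Since $p'<2(d-1)/(d-2)$, the trace theorem and Theorem \ref{known} give, for $p\le a\le p'$,
\begin{equation}\label{split}
\cL_0u''=0,\qquad \|u'\|_{H^2(\R^d)}+\|(\nabla u'')^*\|_{L^a(\bO)}\le C[u]_a .
\end{equation}
By \eqref{nt} and the Sobolev and trace inequalities, it follows that
\begin{equation}\label{layer}
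\|\nabla u\|_{L^{ad/(d-1)}(\Omega)}+r^{-1/a}\|\nabla u\|_{L^a(O_r)}\le C[u]_a .
\end{equation}

If $\cL_\e v=0$ in $B(x,r)\subset\Omega$, then $v$ is continuous and
\begin{equation}\label{sup}
\sup_{B(x,r/2)}|v|\le C\av{v}_{x,r}.
\end{equation}
This is De Giorgi's theorem if $m=1$, and is due to Avellaneda and Lin \cite{AL} if $m\ge2$.

\medskip
\noindent{\it The radial maximal operator.}
As in \cite{KLS}, fix a bi-Lipschitz map $(Q,t)\mapsto\Lambda_t(Q)$ from $\bO\times(-c,0]$ onto a neighborhood of $\bO$ in $\overline\Omega$, with $\Lambda_0(Q)=Q$. We call its image the collar, and we put $\cM(v)(Q)=\sup_{-c<t<0}|v(\Lambda_t(Q))|$.

\medskip
\noindent{\it Cylinders and null solutions.}
There are $K\ge1$ and a small $r_0>0$ such that for $Q\in\bO$ and $r\le2r_0$ a truncated coordinate cylinder $Z(Q,r)$ satisfies
$$
\Omega\cap B(Q,r)\subset Z(Q,r)\subset\Omega\cap B(Q,Kr).
$$
The rescaled cylinders have uniform Lipschitz character. We fix one $p$ for which Theorem \ref{known} holds in them, in the unit ball and in $\Omega$.

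A \emph{null solution} in $B(Q,r)$ is a weak solution of the homogeneous system in $\Omega\cap B(Q,r)$ with zero Dirichlet or zero Neumann data on $\bO\cap B(Q,r)$, according to the case. Put
$$
e(v;Q,r)=\av{v}_{Q,r}\ \text{ in case (D)},\qquad e(v;Q,r)=\inf_{c\in\R^m}\av{v-c}_{Q,r}\ \text{ in case (N)} .
$$
For null solutions, the Caccioppoli and Poincar\'e inequalities give
\begin{equation}\label{cacc}
r\av{\nabla v}_{Q,r/2}\le Ce(v;Q,r),\qquad e(v;Q,r/K)\le Cr\av{\nabla v}_{Q,r}.
\end{equation}

\medskip
\noindent{\it Boundary cubes.}
Let $L$ be a large power of $2$, to be chosen, and let $r_j=r_0L^{-j}$. Thinning out the usual dyadic cubes on $\bO$ (see \cite{DS}), we obtain nested Borel partitions $\cD_0,\cD_1,\dots$ of $\bO$ with the following property. Each $I\in\cD_j$ has a point $Q_I\in I$ and a radius $r_I=r_j$ with
$$
I\subset B(Q_I,r_I/(32K)),\qquad \sigma(I)\approx r_I^{d-1},
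$$
with constants independent of $L$. Let $\cD$ be the disjoint union of the $\cD_j$. The children of $I\in\cD_j$ are the cubes of $\cD_{j+1}$ contained in it.

We write $e(v,I)=e(v;Q_I,r_I)$ and $\av v_I=\av v_{Q_I,r_I}$. For $h:\cD\to[0,\infty)$ put
$$
\|h\|_j=\Big(\sum_{I\in\cD_j}r_j^d\,h(I)^q\Big)^{1/q},\qquad
\|h\|_\Omega=\Big(\sum_j\|h\|_j^q\Big)^{1/q},\qquad
\cN h(Q)=\sup_{I\ni Q}h(I),
$$
with the usual convention if $q=\infty$. A family $\cB\subset\cD$ is a \emph{Carleson family} if $\sum_{J\in\cB,\,J\subset I}\sigma(J)\le C\sigma(I)$ for all $I$.

\section{Homogenization in Lipschitz domains}

Put $\|v\|_\circ=\|v\|_{L^2(\Omega)}+\|v\|_{L^p(\bO)}$. This section is devoted to the following estimates.

\begin{thm}\label{basic}
For all $\e>0$,
\begin{equation}\label{b1}
\|\cE_\e u\|_\circ\le C\min(\e,1)\,[u]_p .
\end{equation}
If we know only that $u\in H^1(\Omega)$ and $\cL_0u=0$, then
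\begin{equation}\label{b2}
\|\cE_\e u\|_{L^2(\Omega)}\le C\e^{1/2}\|\nabla u\|_{L^2(\Omega)} .
\end{equation}
\end{thm}

For $\e\ge1$ both follow from the energy estimate, so let $\e<1$.

Given $b\in L^2(\mathbb T^d;\R^{m\times d})$, let $\chi_b$ be the periodic solution with mean zero of $\dv(b+A\nabla\chi_b)=0$. Let $\bar b$ be the mean of $b+A\nabla\chi_b$. By the usual construction of flux correctors,
$$
b+A\nabla\chi_b-\bar b=\partial_k\Psi_k,
$$
where $\Psi_k\in H^1(\mathbb T^d;\R^{m\times d})$ and the columns satisfy $(\Psi_k)_i=-(\Psi_i)_k$. Put $b_k=A(\chi_b\otimes e_k)-\Psi_k$. This function lies in $L^{p'}(\mathbb T^d)$ by Sobolev's inequality. If $Y$ is a Lipschitz function with compact support in $\Omega$, then
$$
b^\e Y+A^\e\nabla(\e\chi_b^\e Y)=\bar bY+\e\,\partial_k(\Psi_k^\e Y)+\e\, b_k^\e\,\partial_kY .
$$
The field $\partial_k(\Psi^\e_kY)$ is divergence free and compactly supported, so $T_\e$ annihilates it. Hence
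\begin{equation}\label{id}
T_\e(b^\e Y)=T_\e(\bar bY)-\e\chi_b^\e Y+\e T_\e(b_k^\e\partial_kY).
\end{equation}
For $b=(\hat A-A)\xi$ we have $\chi_b=-\chi\xi$ and $\bar b=0$. We then write $b_k=E_k\xi$.

Let $S$ be convolution with a smooth even probability density at scale $\e$, supported in $B(0,\e/2)$. By Fubini's theorem, for periodic $b$ and any set $D$,
\begin{equation}\label{smooth}
\|b^\e Sv\|_{L^a(D)}\le C\|b\|_{L^a(\mathbb T^d)}\|v\|_{L^a(D+B(0,\e/2))}.
\end{equation}
The same holds with $\e\nabla S$ in place of $S$. Let $\eta$ be a Lipschitz cutoff with $\eta=0$ in $O_\e$, $\eta=1$ outside $O_{2\e}$ and $|\nabla\eta|\le1/\e$. Put $X=\eta S\nabla u$. Then \eqref{id} gives
\begin{equation}\label{two}
\cE_\e u=\e\chi^\e X+T_\e(G_1+G_2+\e G_3),
\end{equation}
where
\begin{gather*}
G_1=(1-\eta)(\hat A-A^\e)\nabla u+\e(\partial_k\eta)E_k^\e S\nabla u,\\
G_2=\eta(\hat A-A^\e)(\nabla u-S\nabla u),\qquad G_3=\eta E_k^\e\partial_kS\nabla u .
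\end{gather*}

\begin{lemma}\label{lay}
If $r\ge\e$ and $G\in L^2(\Omega)$ vanishes outside $O_r$, then
$$
\|T_\e G\|_\circ\le Cr^{1/p'}\|G\|_{L^p(\Omega)}\le Cr^{1/2}\|G\|_{L^2(\Omega)} .
$$
\end{lemma}

\begin{proof}
Let $\|F_1\|_{L^2(\Omega)}+\|g_1\|_{L^{p'}(\bO)}\le1$. Let $w_\e\in\cV$ and $w_0\in\cV$ solve the variational problems for $\cL_\e$ and $\cL_0$ with right-hand side $\psi\mapsto\int_\Omega F_1\cdot\psi+\int_{\bO}g_1\cdot\psi$. Then $w_\e=w_0+\cE_\e w_0$ and $[w_0]_{p'}\le C$. We apply \eqref{two} to $u=w_0$.

By \eqref{layer} and \eqref{smooth}, $\|G_1\|_{L^{p'}}\le C\e^{1/p'}$. To bound $\|G_2\|_{L^{p'}}+\e\|G_3\|_{L^{p'}}$ we use the splitting \eqref{split}. By interior estimates and \eqref{nt}, $u''$ contributes at most
$$
C\e\|\nabla^2u''\|_{L^{p'}(\Omega\setminus O_{\e/2})}\le C\e^{1/p'}.
$$
By Sobolev's inequality on cells of size $\e$, $u'$ contributes at most $C\e^{1-d(1/2-1/p')}\le C\e^{1/p'}$.

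We also have $\|\nabla(\e\chi^\e X)\|_{L^{p'}(O_r)}\le C\|\nabla u\|_{L^{p'}(O_{2r})}$. Theorem \ref{known}(ii) and \eqref{layer} now yield $\|\nabla w_\e\|_{L^{p'}(O_r)}\le Cr^{1/p'}$. Since
$$
\int_\Omega T_\e G\cdot F_1+\int_{\bO}T_\e G\cdot g_1=\int_\Omega G\cdot\nabla w_\e,
$$
the first inequality follows by duality. The second is H\"older's inequality.
\end{proof}

\noindent{\it Proof of Theorem \ref{basic}.}
Below, $r$ runs over the numbers $2^j\e$, $j\ge0$, and $R_r=O_{2r}\setminus O_r$.

If $\cL_0u=0$, interior estimates give $\|G_2+\e G_3\|_{L^2(R_r)}\le C(\e/r)\|\nabla u\|_{L^2}$. Also $\|G_1\|_{L^2}+\|\chi^\e X\|_{L^2}\le C\|\nabla u\|_{L^2}$. Applying Lemma \ref{lay} to each piece and summing, we obtain \eqref{b2}.

To prove \eqref{b1}, let $[u]_p=1$ and treat $u'$ and $u''$ separately. In both cases $\|\chi^\e X\|_\circ\le C$ and $\|G_1\|_{L^p}\le C\e^{1/p}$, so that $\|T_\e G_1\|_\circ\le C\e$. For $u'$ we have $\|G_2+\e G_3\|_{L^2}\le C\e$, and the energy estimate finishes the proof. It remains to consider $G_2$ and $G_3$ for $u''$.

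Call $P$ a \emph{potential} if its components are finite sums of integrals $\int_{\bO}k(x-y)\kappa(y)\,d\sigma(y)$, where $\|\kappa\|_{L^p(\bO)}\le C$ and $k$ is odd, smooth away from $0$ and homogeneous of degree $1-d$. For a potential we have $\|(\delta^j\nabla^jP)^*\|_{L^p(\bO)}\le C$ for $j=0,1,2$. For $j=0$ this is the theorem of Coifman, McIntosh and Meyer \cite{CMM}. For $j\ge1$ it follows from the Hardy--Littlewood maximal theorem. By \eqref{nt},
\begin{equation}\label{pot}
\|\nabla^jP\|_{L^p(O_{3r}\setminus O_{r/2})}\le Cr^{1/p-j},\qquad \|\delta^j\nabla^jP\|_{L^2(\Omega)}\le C .
\end{equation}

Let $U=1_\Omega\nabla u''$. By the divergence theorem, the distributions $\dv(\hat AU)$ and $\partial_iU_j-\partial_jU_i$ on $\R^d$ are measures $\kappa\,d\sigma$ with $|\kappa|\le C(\nabla u'')^*$. The symbol
$$
\xi\mapsto\big((\hat A\xi)\omega,\ (\omega_i\xi_j-\omega_j\xi_i)_{i,j}\big)
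$$
of this first-order system is injective for $\omega\ne0$, by ellipticity. Hence $U$ is obtained from these measures by Fourier multipliers that are odd, smooth away from $0$ and homogeneous of degree $-1$. It follows that $U$ is a potential in $\Omega$. So is its image under any smooth even multiplier homogeneous of degree $0$.

In particular, since $S$ has an even kernel, \eqref{pot} gives $\|G_2\|_{L^p(R_r)}\le C\e^2r^{1/p-2}$. Lemma \ref{lay} then gives $\|T_\e G_2\|_\circ\le C\e^2\sum_r r^{-1}\le C\e$.

We must still show that $\|T_\e G_3\|_\circ\le C$. Write $v\simeq w$ if $\|v-w\|_\circ\le C$. For a scalar potential $P$ and a periodic $b\in L^2$,
\begin{equation}\label{rules}
T_\e\big(b^\e\eta\,\partial_iSP\big)\simeq T_\e\big(\bar b\,\eta\,\partial_iSP\big),\qquad\qquad
T_\e\big(b^\e(\partial_i\eta)SP\big)\simeq0 .
\end{equation}
The second relation follows from Lemma \ref{lay} and \eqref{pot}. For the first, use \eqref{id} with $Y=\eta\,\partial_iSP$. The term $\e\chi_b^\e Y$ has zero trace and is bounded in $L^2$ by \eqref{pot}. The last term of \eqref{id} has norm at most $C\e\sum_rr^{1/p'}r^{1/p-2}\le C$.

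Define constant matrices $C_k$ by $C_k\xi=\bar b$ for $b=E_k\xi$. Define $u_1$ and $\Sigma_k$ on $\R^d$, by means of the Fourier transform, through
$$
\dv(\hat A\nabla u_1)=\dv(C_k\partial_kU),\qquad J=C_k\partial_kU-\hat A\nabla u_1,\qquad
(\Sigma_k)_i=\Delta^{-1}(\partial_kJ_i-\partial_iJ_k).
$$
Both are images of $U$ under even multipliers of degree $0$, so they are potentials. Since $\dv J=0$, we have
$$
C_k\partial_k\nabla u''=\hat A\nabla u_1+\partial_k\Sigma_k\quad\text{in }\Omega .
$$
Moreover $T_\e(\partial_k(\eta S\Sigma_k))=0$ by antisymmetry. Repeated use of \eqref{rules} gives
$$
T_\e G_3\simeq T_\e(\eta C_k\partial_kS\nabla u'')\simeq T_\e(\eta\hat A\nabla Su_1)\simeq T_\e(\eta A^\e\nabla Su_1)\simeq T_\e\big(A^\e\nabla(\eta Su_1)\big)=\eta Su_1 .
$$
In the third step we used that $\bar b=0$ for $b=(\hat A-A)\xi$. Finally, $\|\eta Su_1\|_\circ\le C$ by \eqref{pot}. \qed

\section{Local estimates}

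In case (D) we write $g=\nabla_{\tan}f$. Put
\begin{gather*}
\Theta(x,r)=\Big(r^{1-d}\int_{B(x,r)\cap\bO}|g|^p\,d\sigma\Big)^{1/p}+r\av F_{x,r},\qquad
\Phi(x,r)=\av{\nabla u_0}_{x,r}+\Theta(x,r),\\
\cW F(x)=\int_0^{\operatorname{diam}\Omega}\av F_{x,r}\,dr .
\end{gather*}
For a cube $I$ let $\Theta(I)=\Theta(Q_I,2Kr_I)$ and $\Phi(I)=\Phi(Q_I,2Kr_I)$. The goal of this section is a bound for the error on all cubes that is uniform in $\e$.

\begin{thm}\label{cubes}
Let $s$ be admissible. There are $L$ and $\kappa>0$ such that, whenever $N_2<\infty$, some function $h\ge\Phi+N_2$ on $\cD$ satisfies
\begin{equation}\label{eh}
e(z_\e,I)\le\e\min\{1,(r_I/\e)^\kappa\}\,h(I)\qquad\text{for all }I\in\cD\text{ and }0<\e<1/2 .
\end{equation}
Moreover, $\|h\|_\Omega$ and $\|\cN h\|_{L^s(\bO)}$ are bounded by the right-hand sides of \eqref{Hq} and \eqref{Hs} respectively, and by $CN_2$ if $s=2$. If $s=\infty$, then
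$$
h(I)\le CN_2+C\max_{I'\supseteq I}\Phi(I').
$$
\end{thm}

We first record an interior estimate, which reduces pointwise bounds to \eqref{eh}.

\begin{lemma}\label{int}
Let $x\in\Omega$, $\rho=\delta(x)$ and $\cW F(x)<\infty$. Then $x$ is a Lebesgue point of $z_\e$, and
$$
|z_\e(x)|\le C\av{z_\e}_{x,\rho}+C\min(\e,\rho)\big\{\av{\nabla u_0}_{x,\rho}+\cW F(x)\big\}.
$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the quantity in braces. Put $\rho_j=2^{-j}\rho$, $B_j=B(x,\rho_j)$ and $\gamma_j=\rho_j\av{\nabla^2u_0}_{x,\rho_j}$ for $j\ge1$. Subtracting from $u_0$ the Newtonian potentials of the restrictions of $F$ to dyadic annuli and to $B_{j-1}$, we find
$$
\av{\nabla^2u_0}_{x,\rho_j}\le C\rho^{-1}\av{\nabla u_0}_{x,\rho}+C\sum_{0\le i<j}\av F_{x,\rho_i}.
$$
Hence $\sum_j\gamma_j\le C\Gamma$. The means $\xi_j$ of $\nabla u_0$ over $B_j$ satisfy $|\xi_j-\xi_{j+1}|\le C\gamma_j$. It follows that $\av{\nabla u_0}_{x,\rho_j}\le C\Gamma$ for all $j$.

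We now choose functions $y_j$ such that $v_j=z_\e-y_j$ solves $\cL_\e v_j=0$ in $B_j$. If $\rho_j<\e$, take $y_j\in H^1_0(B_j)$. The energy estimate gives $\av{y_j}_{x,\rho_j}\le C\rho_j\Gamma$. If $\rho_j\ge\e$, take
\begin{equation}\label{yj}
y_j=\e\chi^\e\xi_j+\cE_\e(u_0-\ell_j).
\end{equation}
Here $\cE_\e$ refers to the Dirichlet problem in $B_j$, and $\ell_j$ is the affine function with gradient $\xi_j$ and the same mean as $u_0$. By \eqref{b1}, rescaled, and Poincar\'e's inequality,
$$
\av{y_j-\e\chi^\e\xi_j}_{x,\rho_j}\le C\e\gamma_j.
$$
Altogether,
$$
\av{y_1}_{x,\rho_1}+\sum_{j\ge1}\av{y_j-y_{j+1}}_{x,\rho_{j+1}}\le C\min(\e,\rho)\Gamma,\qquad \av{y_j}_{x,\rho_j}\to0 .
$$
Apply \eqref{sup} to $v_1$ and to the solutions $v_{j+1}-v_j=y_j-y_{j+1}$. This shows that $\sum_j\sup_{B_{j+2}}|v_{j+1}-v_j|$ converges. Hence $x$ is a Lebesgue point of $z_\e$ with value $\lim v_j(x)$, and this value obeys the stated bound.
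\end{proof}

\begin{lemma}\label{loc}
Let $Q\in\bO$ and $r\le r_0$. Then $z_\e=y+v$ in $\Omega\cap B(Q,r)$, where $v$ is a null solution of $\cL_\e$ in $B(Q,r)$ and
\begin{equation}\label{loc1}
\av y_{Q,r}+r^{1-d}\int_{B(Q,r)\cap\bO}|y|\,d\sigma\le C\min(\e,r)\,\Phi(Q,2Kr).
\end{equation}
Moreover, for some $\kappa_0>0$ and all $0<\theta<1$,
\begin{equation}\label{loc2}
\av{1_{O_{\theta r}}\nabla u_0}_{Q,r}\le C\theta^{\kappa_0}\Phi(Q,2Kr).
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Let $Z=Z(Q,2)$, and let $\zeta\in C_c^\infty(B(Q,2))$ equal $1$ on $B(Q,1)$. Put $u=\zeta(u_0-c)$, where $c$ is the mean of $u_0$ over $Z$. By the Poincar\'e and trace inequalities, $[u]_p\le C\Phi(Q,2K)$ in the domain $Z$.

Let $y=\cE_\e u$, computed in $Z$. In $B(Q,1)$ the functions $y$ and $z_\e$ satisfy the same equation and the same boundary condition. Thus \eqref{loc1} follows from \eqref{b1}. Estimate \eqref{loc2} follows from \eqref{layer} and H\"older's inequality, since $pd/(d-1)>2$.
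\end{proof}

The next lemma is the main step. Put $a(I)=r_I\av{\nabla u_0}_{Q_I,2Kr_I}$. We denote by $A'$ any constant symmetric matrix satisfying \eqref{ell}.

\begin{lemma}\label{step}
Let $s$ be admissible. There are $L$, $\tau>0$, a Carleson family $\cB$, and weights $\lambda_{A'}(J)\ge1/L$, all independent of $\e$ and of the data, with the following properties. Here $J$ runs over the children of a cube $I$.
\begin{enumerate}
\item[\textup{(i)}] $\|(\lambda_{A'}(J))_J\|_{\ell^s}\le\frac14L^{(d-1)/s}$.
\item[\textup{(ii)}] $\lambda_{A'}(J)\le\frac14$ if $I\notin\cB$.
\item[\textup{(iii)}] The inequality
$$
e(z_\e,J)\le\lambda_{A'}(J)\,e(z_\e,I)+C\min(\e,r_I)\Phi(I)
$$
holds in each of the following situations: $m=1$; $A'=\hat A$ and $\e\le\tau r_I$; $|A^\e-A'|\le\tau$ in $B(Q_I,r_I)$.
\item[\textup{(iv)}] $a(J)\le\lambda_{\hat A}(J)\,a(I)+Cr_I\Theta(I)$.
\end{enumerate}
\end{lemma}

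\begin{proof}
Rescale so that $Q_I=0$ and $r_I=1$, and put $\rho=1/(2K)$. For large $L$, all the balls $B(Q_J,4K/L)$ lie in $B(0,\rho/8)$. Constants in this proof are independent of $L$ unless they carry a subscript $L$.

Let $\mathcal H(t)$ be the closed subspace of $L^2(\Omega\cap B(0,t))$ that consists of the null solutions of $\dv A'\nabla$ in $B(0,t)$. Put
$$
\lambda^0(J)=\sup\big\{L^{-1}\av{\nabla v}_{Q_J,2K/L}:\ v\in\mathcal H(\rho),\ \|v\|_{\mathcal H(\rho)}\le1\big\}.
$$
We first assume that $m\ge2$, and we set $\lambda_{A'}=C_0\lambda^0+1/L$ with a large constant $C_0$.

\smallskip
\emph{Proof of \textup{(i)}.}
By Caccioppoli's inequality, the restriction $\mathcal H(t)\to\mathcal H(t')$, for $t'<t\le\rho$, factors through the embedding $H^1(Z(0,1))\subset L^2(Z(0,1))$. Its $n$-th singular value is therefore $O(n^{-1/d})$. The restriction $\mathcal H(\rho)\to\mathcal H(\rho/2)$ is a product of $d$ such maps. Its singular values are thus $O(1/n)$, and it is a Hilbert--Schmidt operator. For an orthonormal basis $(v_n)$ of $\mathcal H(\rho)$ we conclude that
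$$
\sum_n\|v_n\|^2_{\mathcal H(\rho/2)}\le C,\qquad\qquad
\lambda^0(J)\le L^{-1}\Big(\sum_n\av{\nabla v_n}^2_{Q_J,2K/L}\Big)^{1/2}.
$$
Let $\zeta\in C_c^\infty(B(0,\rho/4))$ equal $1$ on $B(0,\rho/8)$. We apply \eqref{layer}, for the matrix $A'$ and with $a=p'$, to $\zeta v_n$ in $Z(0,1)$. The balls $B(Q_J,2K/L)$ have bounded overlap and lie within distance $2K/L$ of the boundary. Hence
$$
\sum_J\av{\nabla v_n}^{p'}_{Q_J,2K/L}\le CL^d\int_{O_{2K/L}\cap B(0,\rho/8)}|\nabla v_n|^{p'}\le CL^{d-1}\|v_n\|^{p'}_{\mathcal H(\rho/2)} .
$$
Minkowski's inequality now gives $\|\lambda^0\|_{\ell^{p'}}\le CL^{(d-1)/p'-1}$. There are at most $CL^{d-1}$ children, so
$$
\|\lambda_{A'}\|_{\ell^s}\le C C_0\,L^{(d-1)/\min(s,p')-1}.
$$
The exponent is strictly smaller than $(d-1)/s$, because $p'>2$ and $(d-1)/s\ge(d-3)/2$. This gives (i) for large $L$.

\smallskip
\emph{Proof of \textup{(ii)}.}
We claim that there is $C_1$ with the following property. For each $L$ there is $\beta>0$ such that $\lambda^0(J)\le C_1/L$ whenever $\bO\cap B(0,1)$ lies within distance $\beta$ of a hyperplane.

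To see this, fix $L$ and take a sequence of domains with $\beta\to0$, together with matrices $A'$, centers $Q_J$ and normalized elements of $\mathcal H(\rho)$. The boundaries are uniformly Lipschitz graphs, and the solutions are bounded in $H^1$ on $B(0,\rho/2)$. Along a subsequence, the graphs converge uniformly to a hyperplane, and the matrices and centers converge. The solutions converge, weakly in $H^1$ and strongly in $L^2$ on $B(0,\rho/4)$, to a null solution $v$ of a constant coefficient system in a half-space.

We have $|\nabla v|\le C$ in $B(0,\rho/8)$. Hence $e(\,\cdot\,;Q_J,4K/L)\le C/L$ for the late terms of the subsequence. By \eqref{cacc}, the claim follows by contradiction.

Fix $L\ge4(C_0C_1+1)$ for which (i) holds. Let $\cB$ consist of the cubes that fail the flatness condition with the corresponding $\beta$. This is a Carleson family, by the weak geometric lemma for Lipschitz graphs \cite{Do,DS}.

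\smallskip
\emph{Proof of \textup{(iii)}.}
Let $v$ be a null solution of $\cL_\e$ in $B(0,1)$ with $e(v,I)=1$. In case (N) we subtract its mean. Let $Z=Z(0,\rho)$. By \eqref{cacc}, $\|v\|_{H^1(Z)}\le C$. With $\cV$ now referring to $Z$, define $v_0\in v+\cV$ by
$$
\int_ZA'\nabla v_0\cdot\nabla\psi=\int_ZA^\e\nabla v\cdot\nabla\psi\qquad\text{for all }\psi\in\cV .
$$
Then $v_0\in\mathcal H(\rho)$ and $\|v_0\|_{H^1(Z)}\le C$.

We have $\|v-v_0\|_{L^2(Z)}\le C\tau^{1/2}$. This follows from \eqref{b2} if $A'=\hat A$ and $\e\le\tau$, and from the energy estimate if $|A^\e-A'|\le\tau$. By \eqref{cacc},
$$
e(v,J)\le C\lambda^0(J)+CL^{d/2}\tau^{1/2}\le\lambda_{A'}(J),
$$
provided that $C_0$ is large and $\tau$ is small in terms of $L$. Apply this to the null solution in Lemma \ref{loc}, and use \eqref{loc1}. This gives (iii).

\smallskip
\emph{Proof of \textup{(iv)}.}
There is a function $y$ on $Z(0,2)$ with $\|\nabla y\|_{L^2}\le C\Theta(I)$ such that $u_0-y$ is a null solution of $\cL_0$ in $B(0,1)$. In case (D), solve $\cL_0y=F$ with boundary values $c+\zeta_1(f-c)$. Here $\zeta_1$ is the cutoff from Lemma \ref{loc}, and $c$ is the mean of $f$ over $\bO\cap\partial Z(0,2)$. In case (N), solve the Neumann problem with the data $F$ and $g$ restricted to $B(0,1)$, adding a constant source in $Z(0,2)\setminus B(0,1)$ for compatibility.

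The bound on $\nabla y$ is the energy estimate, since $p>2(d-1)/d$ implies $W^{1,p}\subset H^{1/2}$ and $L^p\subset H^{-1/2}$ on the boundary. By \eqref{cacc}, $e(u_0-y,I)\le Ca(I)+C\Theta(I)$. Hence
$$
a(J)\le C\lambda^0(J)a(I)+C_L\Theta(I),
$$
which is (iv) for large $C_0$.

\smallskip
Finally, let $m=1$. De Giorgi's boundary estimate, which follows by flattening and reflection, gives
$$
L^{-1}\av{\nabla v}_{Q_J,2K/L}\le CL^{-\alpha}e(v,I)
$$
for some $0<\alpha<1$ and all null solutions of $\cL_\e$, $\e\ge0$. We take $\lambda_{A'}=C_0L^{-\alpha}$ and $\cB=\emptyset$. Then (i) and (ii) hold for large $L$, and (iii) and (iv) follow as above.
\end{proof}

\noindent{\it Proof of Theorem \ref{cubes}.}
Suppose that $m\ge2$. Choose finitely many matrices $A^\nu$, $\nu\ge1$, and $\tau'>0$ such that on every ball of radius $\tau'$ we have $|A-A^\nu|\le\tau$ for some $\nu$. If $m=1$, take the single matrix $A^1=\hat A$ and $\tau'=1$.

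Put $k=\Phi+N_2$. Define $h_0=h_\nu=k$ on $\cD_0$. For a child $J$ of $I$ put
$$
h_0(J)=\lambda_{\hat A}(J)h_0(I)+k(I),\qquad
h_\nu(J)=2\lambda_{A^\nu}(J)h_\nu(I)+h_0(I)+k(I).
$$
Since $k(J)\le Ck(I)$ and the weights are bounded, we have $k\le Ch_0$ and $h_0\le Ch_\nu$. Let $h$ be a large multiple of $\sum_{\nu\ge1}h_\nu$. The bounds on $h$ follow from two applications of Proposition \ref{tree} and from Proposition \ref{data}.

To prove \eqref{eh}, fix $\e$ and a chain $I_0\supset I_1\supset\cdots$ with $I_j\in\cD_j$. Put $e_j=e(z_\e,I_j)$. Let $j_*$ be the first index with $r_j\le\tau'\e$, so that $r_{j_*}\approx\e$.

By \eqref{b1}, $e_0\le C\e N_2$. Lemma \ref{step}(iii) applies with $A'=\hat A$ at all but a bounded number of the steps $j<j_*$. At the remaining steps we use
$$
e_{j+1}\le L^{d/2}e_j\le L^{d/2+1}\lambda_{\hat A}(I_{j+1})\,e_j .
$$
By induction, $e_j\le C\e h_0(I_j)$ for $j\le j_*$.

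The balls $B(Q_{I_j},r_j)$ are nested. Hence one matrix $A^\nu$ can be used in Lemma \ref{step}(iii) for all $j\ge j_*$. Since $2^{j-j_*}r_j\le C\e$, the numbers $\tilde e_j=2^{j-j_*}e_j$ satisfy
$$
\tilde e_{j+1}\le2\lambda_{A^\nu}(I_{j+1})\,\tilde e_j+C\e\,k(I_j).
$$
Therefore $\tilde e_j\le C\e h_\nu(I_j)$ for $j\ge j_*$. This is \eqref{eh} with $L^\kappa=2$. \qed

\section{Dirichlet boundary condition}

Let $\Omega'$ be the set of points $x=\Lambda_t(Q)$, $t<0$, with $4|x-Q|\le r_0$. For such $x$ let $I_x$ be the cube of the latest generation with $Q\in I_x$ and $r_{I_x}\ge4|x-Q|$. Then $r_{I_x}\approx\delta(x)$ and $B(x,\delta(x))\subset B(Q_{I_x},r_{I_x})$. For any function $h\ge0$ on $\cD$, the function $h^\Omega(x)=h(I_x)1_{\Omega'}(x)$ satisfies
\begin{equation}\label{transfer}
\|h^\Omega\|_{L^q(\Omega)}\le C\|h\|_\Omega,\qquad \cM(h^\Omega)\le\cN h .
\end{equation}
Outside $\Omega'$ we have $\delta\ge c$. Thus Lemma \ref{int} and \eqref{b1} give, for either boundary condition,
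\begin{equation}\label{reduce}
|z_\e(x)|\le C\big\{\av{z_\e}_{I_x}+\min(\e,r_{I_x})\Phi(I_x)\big\}1_{\Omega'}(x)+C\e\big\{N_2+\cW F(x)\big\}.
\end{equation}

\noindent{\it Proof of Theorem \ref{thmD}.}
In case (D) we have $\av{z_\e}_I=e(z_\e,I)\le\e h(I)$, with $h$ from Theorem \ref{cubes}. By \eqref{reduce}, inequality \eqref{point} holds with
$$
H=C\{h^\Omega+N_2+\cW F\}.
$$
Estimates \eqref{Hq} and \eqref{Hs}, and their form for $s=2$, follow from \eqref{transfer}, Theorem \ref{cubes} and Proposition \ref{data}(a). \qed

\begin{remark}
If $m=1$ or $d\le3$, we may use Theorem \ref{cubes} with $s=\infty$ for all data with $N_2<\infty$. The majorant is then explicit. In case (D),
\begin{align*}
|u_\e(x)-u_0(x)|\le{}& C\e\sup_{r\ge\delta(x)}\Big\{\av{\nabla u_0}_{x,r}+\Big(r^{1-d}\int_{B(x,r)\cap\bO}|\nabla_{\tan}f|^p\,d\sigma\Big)^{1/p}\Big\}\\
&+C\e\big\{\cW F(x)+N_2\big\}.
\end{align*}
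\end{remark}

\section{Neumann boundary condition, part I}

\noindent{\it Proof of Theorem \ref{thmN}.}
Let $J$ be a child of $I$. The means of $z_\e$ over $\Omega\cap B(Q_J,r_J)$ and over $\Omega\cap B(Q_I,r_I)$ differ by at most $Ce(z_\e,I)$. Summing over the ancestors of a cube, and using \eqref{b1} in generation $0$, we get
\begin{equation}\label{anc}
\av{z_\e}_I\le C\e N_2+C\sum_{I'\supseteq I}e(z_\e,I').
\end{equation}
For a function $h$ on $\cD$ put $\tilde h(I)=\sum_{I'\supseteq I}h(I')$. A cube has at most $CL^{l(d-1)}$ descendants $l$ generations below it. Since $q<\infty$, it follows that
\begin{equation}\label{hardy}
\|\tilde h\|_\Omega\le C\sum_{l\ge0}L^{-l/q}\|h\|_\Omega\le C\|h\|_\Omega .
\end{equation}
Now let $h$ be given by Theorem \ref{cubes}. By \eqref{reduce}, \eqref{anc} and \eqref{hardy}, the function $H=C\{\tilde h^\Omega+N_2+\cW F\}$ satisfies \eqref{point} and \eqref{Hq}.

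Next, $\sum_j\min\{1,(r_j/\e)^\kappa\}\le C|\ln\e|$. Hence \eqref{eh}, \eqref{anc} and \eqref{reduce} give
$$
\cM(z_\e)\le C\e|\ln\e|\,\cN h+C\e\,\cM(\cW F).
$$
This proves the assertion about the second function in \eqref{Nmax}.

For the first function we pass to means on the boundary. Let $(z_\e)_I$ denote the mean of the trace of $z_\e$ over $I$. Write $z_\e=y+v$ as in Lemma \ref{loc}, with $Q=Q_I$ and $r=r_I$. Let $c$ be the mean of $v$ over $\Omega\cap B(Q_I,r_I)$. The trace inequality and \eqref{cacc} give $\sigma(I)^{-1}\int_I|v-c|\,d\sigma\le Ce(v,I)$. Together with \eqref{loc1} and \eqref{eh}, this yields
$$
\av{z_\e-c}_I+\frac1{\sigma(I)}\int_I|z_\e-c|\,d\sigma\le C\e h(I).
$$
Consequently,
\begin{equation}\label{cot}
\frac1{\sigma(I)}\int_I|z_\e-(z_\e)_I|\,d\sigma\le C\e h(I),\qquad
\av{z_\e}_I\le C|(z_\e)_I|+C\e h(I).
\end{equation}
For $I\in\cD_0$ we also have $|(z_\e)_I|\le C\e h(I)$, by \eqref{b1}. By \eqref{reduce} and the second inequality in \eqref{cot},
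$$
\e^{-1}\cM(z_\e)(Q)\le C\sup_{I\ni Q}|(z_\e/\e)_I|+C\,\cN h(Q)+C\cM(\cW F)(Q).
$$
By the first inequality in \eqref{cot}, Proposition \ref{jn} applies to the functions $b_k=z_{\e_k}/\e_k$. This completes the proof. \qed

\section{Neumann boundary condition, part II}

In this section we prove Theorem \ref{thmC}. Put
$$
\alpha(t)=\frac{\cos2\pi t}{4\pi},\qquad a=1+\alpha',\qquad A(y)=\operatorname{diag}\big(a(y_2),\,1/a(y_2)\big).
$$
Then $\hat A$ is the identity, and $u_0=x_1+\text{const}$.

Fix a bounded, simply connected, smooth domain that coincides with $\{x_2>0\}$ in the square $(-1,2)^2$. We obtain $\Omega$ by replacing this part of it with $\{x_2>\phi(x_1)\}$. Here $\phi$ is smooth, vanishes outside $[0,1]$, and has $\|\phi\|_{C^1}\le1/10$. All these domains have uniform Lipschitz character.

\begin{lemma}\label{hilb}
Let $\e\le1/10$ and $D=(t_0-\rho,t_0+\rho)\subset(0,1)$. Suppose that $\phi=c+\psi$ on $D$, with $c\in\e\mathbb Z$. Suppose also that $\beta=\alpha(\psi/\e)$ satisfies
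\begin{equation}\label{small}
(\e+\|\psi\|_{C^1(D)})(1+\|\beta\|_{C^3(D)})\le1 .
\end{equation}
Then
$$
\Big|\e^{-1}z_\e(t_0,\phi(t_0))-\frac1\pi\,\mathrm{p.v.}\!\int_D\frac{\beta(t)}{t_0-t}\,dt\Big|\le C_\rho ,
$$
where $C_\rho$ depends only on $\rho$.
\end{lemma}

\begin{proof}
The uniformly bi-Lipschitz map $x\mapsto x_1+i(x_2+\e\alpha(x_2/\e))$ carries the quadratic form of $\cL_\e$ to the Dirichlet integral on a domain $\Omega_\e\subset\mathbb C$. Let $W$ be $z_\e/\e$ in the new variable. Let $V$ be the harmonic function in $\Omega_\e$ whose boundary values correspond to $\alpha(x_2/\e)$. For every smooth $\varphi$,
$$
\int_{\Omega_\e}\nabla W\cdot\nabla\varphi=\frac1\e\int_\Omega(1-a(x_2/\e))\,\partial_1\varphi\,dx
=-\int_\Omega d\varphi\wedge d\big(\alpha(x_2/\e)\big)=-\int_{\Omega_\e}d\varphi\wedge dV .
$$
The harmonic conjugate of $V$ satisfies the same identity, so $V+iW$ is holomorphic. We have $|V|\le1$ by the maximum principle, and $\|W\|_{L^2}\le C$ by \eqref{b1}.

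Over $D$ the lower boundary of $\Omega_\e$ is the graph of $c+\gamma$, where $\gamma=\psi+\e\beta$. We have $\|\gamma\|_{C^1}\le C(\e+\|\psi\|_{C^1})$. Let $\zeta\in C_c^\infty(D)$ equal $1$ on the middle half of $D$, with $0\le\zeta\le1$, and put
$$
\Xi(w)=\frac i\pi\int\frac{\zeta(t)\beta(t)}{w-t}\,dt,\qquad \operatorname{Im}w>0 .
$$
On the real axis $\operatorname{Re}\Xi=\zeta\beta$, and $\operatorname{Im}\Xi$ is the Hilbert transform of $\zeta\beta$. Also $\|\Xi\|_{C^2}\le C_\rho\|\beta\|_{C^3}$. The function
$$
\Upsilon(w)=(V+iW)(w)-\Xi(w-ic+i\|\gamma\|_\infty)
$$
is holomorphic in the part of $\Omega_\e$ between this graph and the line $\operatorname{Im}w=1$, and its real part is bounded. By \eqref{small}, the boundary values of $\operatorname{Re}\Upsilon$ over the middle half of $D$ have Lipschitz constant at most $C_\rho$.

The boundary H\"older estimate for harmonic functions now gives $|\Upsilon'|\le C_\rho\,l^{\kappa-1}$, for some $\kappa>0$, at height $l$ above the boundary point $w_0=t_0+i(c+\gamma(t_0))$. Since $|\Upsilon(t_0+i/2)|\le C$, integration gives $|\Upsilon(w_0)|\le C_\rho$. By \eqref{small}, it follows that $|W(w_0)-\operatorname{Im}\Xi(t_0)|\le C_\rho$. Removing $\zeta$ changes the principal value by $O(1)$.
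\end{proof}

We shall choose $\phi$ so that, for many points $t_0$, some $\e$ makes $\beta(t)$ imitate the sign of $t-t_0$. Suppose we are given positive integers $\nu_i$ and numbers $\theta_j\in[0,1]$, for $0\le i,j<2^n$. Call a pair $(i,j)$ with $i\ne j$ \emph{good} if
$$
\operatorname{sgn}(j-i)\cos(2\pi\nu_i\theta_j)\ge1/2 ,
$$
and \emph{bad} otherwise. Call $i$ good if the sum of $|i-j|^{-1}$ over the bad pairs $(i,j)$ is at most $n/100$.

\begin{lemma}\label{arith}
For large $n$ there are positive integers $\nu_i\le R$ and dyadic rationals $\theta_j\in[0,1]$ such that at least half of the indices $i$ are good. This can be achieved in either of two ways:
\begin{enumerate}
\item[\textup{(a)}] $R=16^{2^n}$, and all $\nu_i$ are powers of $2$;
\item[\textup{(b)}] $R=2^{6000n^2+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pair is good if $\nu_i\theta_j$ is within $1/6$ of $\frac121_{\{j<i\}}$ modulo $1$. For (a) take $\nu_i=16^i$ and $\theta_j=\frac12\sum_{j<k<2^n}16^{-k}$. The deviation is at most $1/30$, so all pairs are good.

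For (b) we compare binary expansions by hashing their prefixes. This device is familiar from randomized communication complexity; compare \cite{AW}. Let $b=6000n$. To each binary word $w$ of length $l\in\{0,\dots,n-1\}$ assign, independently, a uniformly distributed integer $\pi(w)\in(lb,(l+1)b]$. Write $i$ and $j$ with $n$ binary digits. Let $P_1(i)$ be the set of prefixes of $i$ that are followed by the digit $1$. Let $P_0(j)$ be the set of prefixes of $j$ that are followed by $0$. Put
$$
\nu_i=2^{bn+1}+\sum_{w\in P_1(i)}2^{\pi(w)},\qquad \theta_j=\frac12\sum_{w'\in P_0(j)}2^{-\pi(w')} .
$$
Modulo $1$, the product $\nu_i\theta_j$ is the sum of the terms $\frac122^{\pi(w)-\pi(w')}$ with $\pi(w')\ge\pi(w)$. A term with $w=w'$ occurs exactly once if $j<i$, and does not occur if $j>i$.

For fixed $w$ and $k\ge0$, the expected number of $w'\ne w$ with $\pi(w')=\pi(w)+k$ is at most $1/b$. The remaining terms therefore have expected sum at most $n/b$. By Markov's inequality, each pair is bad with probability at most $10^{-3}$. So for some choice of $\pi$, the average over $i$ of the sum of $|i-j|^{-1}$ over bad pairs is at most
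$$
2\cdot10^{-3}(1+n\ln2)\le n/200.
$$
At least half of the indices are then good.
\end{proof}

\noindent{\it Proof of Theorem \ref{thmC}.}
We take $\phi=\sum_{l\ge1}\phi_l$, where $\phi_l$ is built from a large integer $n=n_l$. We use Lemma \ref{arith}(a) for odd $l$ and Lemma \ref{arith}(b) for even $l$.

Let $D_j=[j2^{-n},(j+1)2^{-n}]$, and let $D_j'$ be the concentric interval of relative length $1-1/n$. Choose $\omega_j\in C_c^\infty(D_j)$ with $\omega_j=1$ on $D'_j$ and $\|\omega_j\|_{C^k}\le C_k4^{nk}$. Put
$$
P=2^{n^2}R^3,\qquad \phi_l=P^{-1}\sum_j\theta_j\omega_j,\qquad \e_i=\frac1{P\nu_i} .
$$
Then $\|\phi_l\|_{C^k}\le C_k4^{nk}2^{-n^2}$. If the $n_l$ grow fast enough, then $\phi\in C^\infty$, $\|\phi\|_{C^1}\le1/10$, $\sum1/n_l\le1/100$, and at each stage
\begin{equation}\label{tail}
\Big\|\sum_{l'>l}\phi_{l'}\Big\|_{C^3}\le\frac{2^{-n}}{PR}.
\end{equation}

Consider the function $\sum_{l'<l}\phi_{l'}$. Outside finitely many intervals of total length at most $1/100$, it is locally constant, with finitely many dyadic rational values. So we can fix $\rho>0$ and a set $E\subset(0,1)$ with $|E|\ge0.98$, before choosing $n_l$, with the following property. For $t_0\in E$, this function equals one of those values $c$ on $(t_0-\rho,t_0+\rho)\subset(0,1)$. For large $n$ we have $Pc\in\mathbb Z$, and thus $c\in\e_i\mathbb Z$.

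Let $E_l$ be the set of $t_0\in E$ that lie in the middle half of some $D_i$ with $i$ good. Then $|E_l|\ge1/5$. For such $t_0$ take $\e=\e_i$ and $\psi=\sum_{l'\ge l}\phi_{l'}$. We have
$$
\e+\|\psi\|_{C^1}\le C4^n/P,\qquad\|\beta\|_{C^3}\le CR^34^{9n},
$$
so \eqref{small} holds for large $n$.

By \eqref{tail}, $\psi/\e$ differs from the constant $\nu_i\theta_j$ by $O(2^{-n})$ in $C^1(D_j')$. Consider
$$
4\pi\,\mathrm{p.v.}\!\int_{|t-t_0|<\rho}\frac{\beta(t)}{t-t_0}\,dt .
$$
The interval $D_i$, its two neighbors and the two end pieces contribute $O(1)$. Any other interval $D_j$ contributes, up to $O(|i-j|^{-2})$, at least $(\frac12-\frac Cn)|i-j|^{-1}$ if $(i,j)$ is good, and at least $-|i-j|^{-1}$ if it is bad. The sum of $|i-j|^{-1}$ over these $j$ is $2n\ln2-O_\rho(1)$, and $i$ is good. The integral is therefore at least $n/2$ for large $n$.

By Lemma \ref{hilb}, if $n_l$ is large in terms of $\rho$, then
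$$
|z_\e(t_0,\phi(t_0))|\ge c\,n\,\e
$$
with an absolute constant $c>0$. Note that $\e\le2^{-n^2}$. For odd $l$, the number $\e$ is a power of $2$ and $|\ln\e|\le C2^n$, so $n\ge c\ln|\ln\e|$. For even $l$ we have $|\ln\e|\le Cn^2$, so $n\ge c|\ln\e|^{1/2}$.

The points that belong to $E_l$ for infinitely many odd $l$ form a set of measure at least $1/5$. The same holds for even $l$. This proves the theorem. \qed

\section{Convergence rates in $L^q$}

\noindent{\it Proof of Theorem \ref{thmQ}.}
We begin with \eqref{upper}. Fix $\e$, let $j_*$ be as in the proof of Theorem \ref{cubes}, and put $k(I)=\min(\e,r_I)\Phi(I)$.

For all but a bounded number of generations $j$, Lemma \ref{step}(iii) applies to every $I\in\cD_j$, with a matrix $A'$ that may depend on $I$. For these $j$, estimate \eqref{gen} below gives
$$
\|e(z_\e,\cdot)\|_{j+1}\le\tfrac12\|e(z_\e,\cdot)\|_j+C\|k\|_j .
$$
For the other $j$, the left side is at most $C\|e(z_\e,\cdot)\|_j$. Hence $\|e(z_\e,\cdot)\|_\Omega\le C\e N_2+C\|k\|_\Omega$. By \eqref{reduce}, together with \eqref{anc} and \eqref{hardy} in case (N), we obtain
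$$
\|z_\e\|_{L^q(\Omega)}\le C\e N_s+C\|k\|_\Omega .
$$

Now $k(I)\le\e\Theta(I)+\min(1,\e/r_I)\,a(I)$, and $\|\Theta\|_\Omega\le CN_s$ by Proposition \ref{data}(b). By Proposition \ref{data}(c), the generations $j\le j_*$ of the second term have norm at most $C\e\|U_\e\|_{L^q}$. In particular $\|a\|_{j_*}\le C\e\|U_\e\|_{L^q}$. For $j\ge j_*$, Lemma \ref{step}(iv) and \eqref{gen} give
$$
\|a\|_{j+1}\le\tfrac12\|a\|_j+C\e\|\Theta\|_j.
$$
Thus $\|k\|_\Omega\le C\e\{\|U_\e\|_{L^q}+N_s\}$, which proves \eqref{upper}.

Now let $A$ be nondegenerate, so that $\chi\xi\ne0$ for $\xi\ne0$. The solutions of $\cL_1v=0$ form a closed subspace of $L^2((-1,1)^d)$. This subspace contains no $\chi\xi$ with $\xi\ne0$, because a periodic solution with mean zero vanishes. The distance from $\chi\xi$ to the subspace is therefore at least $c|\xi|$.

Put $\rho=2\sqrt d\,\e$, and suppose that $\overline{B(x,\rho)}\subset\Omega$. This ball contains a translate of $(-\e,\e)^d$ by a vector of $\e\mathbb Z^d$. Let $\xi$ be the mean of $\nabla u_0$ over the ball. As in \eqref{yj}, $z_\e=\e\chi^\e\xi+y+v$ in the ball, where $\cL_\e v=0$ and $\av y_{x,\rho}\le C\e^2\av{\nabla^2u_0}_{x,\rho}$. It follows that
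\begin{equation}\label{low}
\av{\nabla u_0}_{x,\rho}\le C\e^{-1}\av{z_\e}_{x,\rho}+C\e\av{\nabla^2u_0}_{x,\rho}.
\end{equation}
Letting $\e\to0$ at Lebesgue points, we get $|\nabla u_0|\le CH$ a.e. Integrating the square of \eqref{low} over compact subsets of $\Omega$, we also get
\begin{equation}\label{fatou}
\liminf_{\e\to0}\e^{-1}\|z_\e\|_{L^2(\Omega)}\ge c\|\nabla u_0\|_{L^2(\Omega)}.
\end{equation}

To prove \eqref{lower}, let $\theta$ be small and put $r=\e/\theta^2$. We may assume that $r\le r_0/3$, since otherwise $\|U_\e\|_{L^q}\le C_\theta N_2$. Split $B(x,r)\cap\Omega$ into the parts where $\delta<\theta r$ and where $\delta\ge\theta r$. On the first part use \eqref{loc2}, centered at a boundary point nearest to $x$. On the second part use \eqref{low}, a covering by balls of radius $\rho$, and the interior $H^2$ estimate at scale $\theta r$. This gives
$$
U_r(x)\le C\e^{-1}\av{z_\e}_{x,2r}+C(\theta^{\kappa_0}+\theta)\,\Phi(x,Cr),
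$$
with $C$ independent of $\theta$.

By Fubini's theorem and Young's inequality, $\|U_{Cr}\|_{L^q}\le C\|U_r\|_{L^q}<\infty$. Take $L^q$ norms, use Proposition \ref{data}(b), and fix $\theta$ small enough to absorb the term containing $U_{Cr}$. We obtain
$$
\|U_r\|_{L^q}\le C\e^{-1}\|z_\e\|_{L^q}+CN_s.
$$
Since $U_\e\le\theta^{-d}U_r$, this proves \eqref{lower}.

Finally, suppose that $u_0$ is not constant. Then $\|U_\e\|_{L^q}$ and, by \eqref{fatou}, $\e^{-1}\|z_\e\|_{L^q}$ are bounded below as $\e\to0$. The terms $N_s$ in \eqref{upper} and \eqref{lower} can therefore be absorbed, with constants depending on $u_0$. \qed

\section{Maximal function estimates}

The three propositions of this section do not involve the oscillating coefficients.

\begin{prop}\label{data}
Let $2\le s\le\infty$.
\begin{enumerate}
\item[\textup{(a)}] $\|\cW F\|_{L^q(\Omega)}+\|\cW F\|_{L^s(\bO)}+\|\cM(\cW F)\|_{L^s(\bO)}\le C\|F\|_{L^s(\Omega)}$.
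\item[\textup{(b)}] $\|\Theta\|_\Omega+\|\cN\Theta\|_{L^s(\bO)}+\sup_{r}\|\Theta(\cdot,r)\|_{L^q(\Omega)}\le CN_s$.
\item[\textup{(c)}] Let $k(I)=\av{\nabla u_0}_{Q_I,2Kr_I}$. Then
$$
\|k\|_\Omega\le C\|\nabla u_0\|_{L^q(\Omega)},\qquad \|k1_{\{r_I\ge c\e\}}\|_\Omega\le C\|U_\e\|_{L^q(\Omega)} .
$$
If $s>2$, then $\|\cN k\|_{L^s(\bO)}\le C\|\cM(\nabla u_0)\|_{L^s(\bO)}$. If $s=2$, then $\|k\|_\Omega+\|\cN k\|_{L^2(\bO)}\le CN_2$.
\end{enumerate}
\end{prop}

\begin{proof}
We give the proof for $s<\infty$. The case $s=\infty$ is immediate.

(a) We have $\av F_{x,r}^s\le Cr^{-d}\int_{B(x,r)\cap\Omega}|F|^s$. Hence $\av F_{\cdot,r}$ has $L^s(\Omega)$ norm at most $C\|F\|_{L^s}$, and supremum at most $Cr^{-d/s}\|F\|_{L^s}$. Its $L^q(\Omega)$ norm is thus at most $Cr^{-1/s}\|F\|_{L^s}$.

A given point lies within distance $r$ of the curve $t\mapsto\Lambda_t(Q)$ only for $Q$ in a set of measure at most $Cr^{d-1}$. So the two boundary norms of $\av F_{\cdot,r}$ obey the same bound. Now integrate in $r$.

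(b) We have $\cN\Theta\le C(M|g|^p)^{1/p}+C\cW F$, where $M$ is the Hardy--Littlewood maximal operator on $\bO$. Since $p<2\le s$, this bounds $\|\cN\Theta\|_{L^s}$. By considering maximal cubes we see that
$$
\sum_{\Theta(I)>t}r_I^d\le C\sigma\{\cN\Theta>t\}^{d/(d-1)},
$$
and hence $\|\Theta\|_\Omega\le C\|\cN\Theta\|_{L^s}$.

The boundary part of $\Theta(\cdot,r)$ has $L^s(\Omega)$ norm at most $Cr^{1/s}N_s$ and supremum at most $Cr^{(1-d)/s}N_s$. Its $L^q$ norm is therefore at most $CN_s$. The other part was estimated in (a).

(c) Associate with each $I$ a ball in $\Omega$ whose radius, distance to $\bO$ and distance to $Q_I$ are all comparable to $r_I$. These balls have bounded overlap. On the ball of $I$, the number $k(I)^2$ is bounded by $C$ times the Hardy--Littlewood maximal function of $1_\Omega|\nabla u_0|^2$. If $r_I\ge c\e$, Fubini's theorem gives the same bound with $1_\Omega U_\e^2$. Since $q>2$, the first two estimates follow.

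Next, $(\cN k)^2\le CM(\cM(\nabla u_0)^2)$, which settles the case $s>2$.

Let $s=2$. Then $\|k\|_\Omega\le CN_2$ by \eqref{layer}. Use the splitting \eqref{split} for $u=u_0$. Applying \eqref{nt} with $a=p$ to $1_{B(Q,r)}\nabla u''$, we obtain
$$
\av{\nabla u''}_{Q,r}^p\le CM\big(((\nabla u'')^*)^p\big)(Q).
$$
Poincar\'e's inequality at dyadic scales gives
$$
\av{\nabla u'}_{Q,r}\le C\|u'\|_{H^2}+C\cW(\nabla^2u')(Q).
$$
The maximal theorem and part (a) now give $\|\cN k\|_{L^2}\le CN_2$.
\end{proof}

\begin{prop}\label{tree}
Let $\cB$ be a Carleson family. Suppose that the weights $\lambda(J)\ge0$ on the children of each cube $I$ satisfy $\|\lambda\|_{\ell^s}\le\frac12L^{(d-1)/s}$, and that $\lambda(J)\le\frac12$ if $I\notin\cB$. Let $h,k\ge0$ satisfy $h\le k$ on $\cD_0$, and
$$
h(J)\le\lambda(J)h(I)+k(I)\qquad\text{whenever $J$ is a child of }I .
$$
Then $\|h\|_\Omega\le C\|k\|_\Omega$ and $\|\cN h\|_{L^s(\bO)}\le C\|\cN k\|_{L^s(\bO)}$. If $s=\infty$, then $h(I)\le2\max_{I'\supseteq I}k(I')$.
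\end{prop}

\begin{proof}
We have $\|\lambda\|_{\ell^q}\le\|\lambda\|_{\ell^s}\le\frac12L^{d/q}$. Thus the recursion in generation $j$ implies
\begin{equation}\label{gen}
\|h\|_{j+1}\le\tfrac12\|h\|_j+C\|k\|_j ,
\end{equation}
and the first estimate follows.

Put $\bar k(I)=\max_{I'\supseteq I}k(I')$ and $w=(h-2\bar k)_+$. Then $w=0$ on $\cD_0$. If $\lambda(J)\le\frac12$, then $h(J)\le\lambda(J)w(I)+2\bar k(I)$, and so $w(J)\le\lambda(J)w(I)$. For $s=\infty$ this applies to every $J$, and it gives $w=0$.

For $s<\infty$ we have, in all cases,
$$
w(J)\le\lambda(J)w(I)+C\,1_{\cB}(I)\,\bar k(I).
$$
Arguing as for \eqref{gen}, with the weights $r_I^{d-1}$ and the exponent $s$, we obtain
$$
\sum_I\sigma(I)w(I)^s\le C\sum_{I\in\cB}\sigma(I)\bar k(I)^s\le C\|\cN k\|_{L^s}^s .
$$
The last step is Carleson's lemma, which applies because $\bar k(I)\le\inf_I\cN k$. Since
$$
\cN h\le2\,\cN k+\Big(\sum_Iw(I)^s1_I\Big)^{1/s},
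$$
the proof is complete.
\end{proof}

The last proposition is a consequence of the Fefferman--Stein inequality \cite{FS} in its exponential, John--Nirenberg form.

\begin{prop}\label{jn}
Let $s<\infty$, and let $b_1,b_2,\ldots\in L^1(\bO)$. Suppose that for every $k$,
$$
\frac1{\sigma(I)}\int_I|b_k-(b_k)_I|\,d\sigma\le h(I)\ \text{ for }I\in\cD,\qquad |(b_k)_I|\le h(I)\ \text{ for }I\in\cD_0 .
$$
Put $m_k(Q)=\sup_{I\ni Q}|(b_k)_I|$. Then
$$
\Big\|\sup_k \frac{m_k}{\ln(k+2)}\Big\|_{L^s(\bO)}\le C\|\cN h\|_{L^s(\bO)}.
$$
\end{prop}

\begin{proof}
We claim that for $t>0$ and $0<\gamma<1$,
\begin{equation}\label{good}
\sigma\{m_k>2t,\ \cN h\le\gamma t\}\le Ce^{-c/\gamma}\sigma\{m_k>t\}.
\end{equation}
Write $b=b_k$ and $E=\{\cN h\le\gamma t\}$. Let $I$ be a maximal cube with $|b_I|>t$, and suppose that it meets $E$. Then $I\notin\cD_0$, and comparison with its parent gives $|b_I|\le t+C\gamma t$.

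Select the maximal subcubes $J$ of $I$ on which the mean of $|b-b_I|$ exceeds $2\gamma t$. Their total measure is at most $\sigma(I)/2$. Every subcube $J$ that is selected, or is not contained in a selected cube, has $|b_J-b_I|\le C\gamma t$. Repeat the selection inside each selected cube that meets $E$, and continue in this way. A point of $E\cap I$ with $m_k>2t$ must survive at least $c/\gamma-2$ rounds. This proves \eqref{good}.

Multiply \eqref{good} by $t^{s-1}$ and integrate over bounded intervals, with a small fixed $\gamma$. This gives $\|m_k\|_{L^s}\le C\|\cN h\|_{L^s}$ for every $k$.

Now apply \eqref{good} with $t\ln(k+2)$ and $\gamma/\ln(k+2)$ in place of $t$ and $\gamma$. Summing over $k$, we get
$$
\sigma\Big\{\sup_k\frac{m_k}{\ln(k+2)}>2t\Big\}\le\sigma\{\cN h>\gamma t\}+C\sum_k(k+2)^{-c/\gamma}\sigma\{m_k>t\}.
$$
Choose $\gamma<c/2$, multiply by $t^{s-1}$, and integrate.
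\end{proof}

\end{document}
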